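\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\mathrm{Hom}^{\bullet}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\hreg}{\mathfrak{h}_{\mathrm{reg}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Stokes matrices of the rational Cherednik algebra]{Stokes matrices of the rational Cherednik algebra associated to a finite Coxeter group}
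\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Stokes matrices of the eigenvalue equations for Dunkl operators, for every finite Coxeter group, every constant parameter $c$, and all regular complex values of the two arguments. For real arguments the entries are the Kazhdan--Lusztig $R$-polynomials at $e^{2\pi i c}$. In general the Stokes matrix is the Gram matrix of a full exceptional collection of complexes of Soergel bimodules, which we construct. This proves an analogue of Dubrovin's conjecture for all finite Coxeter groups, including $H_3$ and $H_4$.
\end{abstract}

\maketitle

\section{Introduction}

The rational Cherednik algebra $H_c(W,\h)$ of a finite Coxeter group $W$ is generated by $W$, the polynomial functions on the reflection representation $\h$, and the Dunkl operators \cite{D}, \cite{EG}. Its category $\mathcal O$ has standard modules $M_c(\tau)$ and irreducible modules $L_c(\tau)$, labelled by the irreducible representations $\tau$ of $W$ \cite{GGOR}.

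A guiding question of the subject is how much of Kazhdan--Lusztig theory is present in these algebras. For classical groups, the characters of the $L_c(\tau)$ are obtained from affine Lie algebras \cite{RSVV}. For $H_3$, Balagovi\'c and Puranik \cite{BP} found them by a case-by-case analysis, and \cite{N}, \cite{LS} treat other exceptional groups. The group $H_3$ is a good test for a general answer, because it has no Lie algebra and no flag variety. It does have Soergel bimodules, which take the place of the flag variety in ordinary Kazhdan--Lusztig theory \cite{So}, \cite{EW}.

We prove a direct relation between Dunkl operators and Soergel bimodules, uniformly in $W$. On the lowest weight space of a standard module the Dunkl operators act by zero. If one asks instead for a regular eigenvalue $-y$, and restricts the eigenvalue equations to the line through a regular point $x$, one obtains an ordinary differential equation for a function with values in $\CC W$:
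$$\frac{dg}{dt}=-\Big(Z+\frac{\Omega}{t}\Big)g,\qquad Z=\mathrm{diag}\big((wx,y)\big)_{w\in W},\qquad \Omega=\sum_{s\text{ reflection}}c(s)s.$$
Its exponents at $t=0$ are the lowest weights of the modules $M_c(\tau)$, up to a common shift. At $t=\infty$ it has an irregular singularity, whose invariants are its Stokes matrices.

The main results are Theorems \ref{mainreal} and \ref{main}. The first says that for real $x,y$ the Stokes matrix is the matrix of $R$-polynomials of $W$. The second treats complex $x,y$, where the exponentials $e^{-t(wx,y)}$ have many different Stokes directions. It attaches to $(x,y)$ a full exceptional collection in the homotopy category of Soergel bimodules. The classes of its objects are the canonical solutions of the equation, and its Gram matrix is the Stokes matrix. One collection serves all values of $c$, which enters only through the grading. When $(x,y)$ moves, the collection changes by mutations, and the monodromy is given by Rouquier complexes.

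As consequences, we characterize the Kazhdan--Lusztig basis by a reality condition on solutions, and show that the order of such a solution at $t=0$ is determined by its two-sided cell. We find the asymptotics of the Dunkl kernel and of the generalized Bessel function at regular complex arguments. We also show that conjugation by a root of the full twist attached to a regular element permutes a full exceptional collection.

Our method has three steps. We construct one solution, an analogue of the Bessel function $K_\nu$, on a very large domain; its translates identify the space of solutions with the Hecke algebra. We then use the order of the numbers $\im(wx,y)$ to mix standard and costandard complexes, and show that the result is locally independent of the chambers containing $\re x$ and $\re y$. Finally, the Phragm\'en--Lindel\"of principle matches the two constructions.

The form of Theorem \ref{main} is taken from Dubrovin's conjecture \cite{Du}, which predicts that Stokes matrices in quantum cohomology are Gram matrices of exceptional collections of coherent sheaves. Equations in which entries of $Z$ coincide are studied in \cite{CDG}. The relation of the monodromy of our equations to the Hecke algebra goes back to Opdam \cite{O}. R\"osler and de Jeu \cite{RJ} found the leading asymptotics of the Dunkl kernel in purely imaginary directions, by a method of Levinson which also underlies our Lemma \ref{K}. For $W=S_n$ the equations are closely related to the dynamical KZ equation, whose Stokes matrices were identified with quantum $R$-matrices by Toledano Laredo and Xu \cite{TX}. On the categorical side we rely on the orthogonality theorem of Libedinsky and Williamson \cite{LW}. For real $y$, our collections include the lifts of Dyer's twisted bases studied in \cite{G}. Eteve \cite{Et} has recently studied roots of the full twist in the Hecke category by a topological argument, for a different purpose. We are not aware of an earlier computation of these Stokes matrices for general $W$.

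This falls short of a uniform character formula for the $L_c(\tau)$. Our theorems concern regular eigenvalues $y$, while category $\mathcal O$ lives at $y=0$. Passing to this limit, computing the connection matrix between $t=0$ and $t=\infty$, and treating complex reflection groups are natural next problems.

Section 2 fixes notation, and Section 3 states the results. Section 4 proves one analytic and one categorical lemma. Section 5 reduces the analytic problem to the case where $\re x$ and $\re y$ are dominant. The proofs of the main theorems occupy Sections 6--8. Section 9 contains the consequences and the example of $H_3$.

\section{Preliminaries}

\subsection{Rational Cherednik algebras}

Let $W$ be a finite Coxeter group acting on a Euclidean space $\h_\RR$. Extend the inner product $(\cdot,\cdot)$ bilinearly to the complexification $\h$. Normalize the roots by $(\alpha,\alpha)=2$, and write $\alpha(x)=(\alpha,x)$, so that $s_\alpha x=x-\alpha(x)\alpha$. Let $C\subset\h_\RR$ be the open dominant chamber, $\hreg$ the complement of the root hyperplanes, $\ell$ the length function, $w_0$ the longest element, and $<$ the Bruhat order. We often use the identity
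\begin{equation}\label{edge}
(wx,y)-(ws_\alpha x,y)=\alpha(x)\cdot(w\alpha)(y).
\end{equation}
For $\alpha>0$ one has $w<ws_\alpha$ if and only if $w\alpha>0$. Hence
\begin{equation}\label{bruhat}
(u\xi,\eta)>(w\xi,\eta)\qquad\text{if } u<w \text{ and } \xi,\eta\in C.
\end{equation}

Let $c$ be a conjugation invariant complex function on the reflections, and $c_\alpha=c(s_\alpha)$. The Dunkl operators are
$$D_\xi=\partial_\xi-\sum_{\alpha>0}c_\alpha\frac{\alpha(\xi)}{\alpha}(1-s_\alpha),\qquad \xi\in\h .$$
They generate a polynomial subalgebra $\mathrm S\h$ of $H_c(W,\h)$. Put $\Omega=\sum_{\alpha>0}c_\alpha s_\alpha$, a central element of $\CC W$. The lowest weight of $M_c(\tau)$ is $h_c(\tau)=\frac12\dim\h-\Omega|_\tau$.

For $y\in\h$, consider the module induced from the character $D_\xi\mapsto-(\xi,y)$ of $\mathrm S\h$. For $y=0$ it is $\bigoplus_\tau M_c(\tau)^{\oplus\dim\tau}$. A homomorphism from it to the holomorphic functions on a $W$-stable open set is the same as a function $\varphi$ with
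\begin{equation}\label{eigen}
D_\xi\varphi=-(\xi,y)\varphi\qquad\text{for all }\xi\in\h .
\end{equation}

\subsection{The Dunkl system}

On $\hreg\times\hreg$ define
$$z_w=(wx,y),\qquad J_w=\im z_w .$$
The \emph{Dunkl system} is the following system for a function $g=\sum_w g_w w$ with values in $\CC W$:
\begin{equation}\label{system}
dg_w=-g_w\,dz_w-\sum_{\alpha>0}c_\alpha\Big(\frac{d\alpha(x)}{\alpha(x)}\,g_{ws_\alpha}+\frac{d\alpha(y)}{\alpha(y)}\,g_{s_\alpha w}\Big).
\end{equation}
For fixed $y$ it is \eqref{eigen}, rewritten for the functions $g_w=\varphi(wx)\prod_{\alpha>0}(\alpha(x)\alpha(y))^{-c_\alpha}$.

The system is integrable. Indeed, its logarithmic part is the sum of two flat KZ connections (see \cite{GGOR}), which commute because they act on opposite sides of $\CC W$. By \eqref{edge}, the entry of this part joining $w$ and $u=ws_\alpha$ is $c_\alpha\, d\log(z_w-z_u)$. So the remaining entries of the curvature are multiples of $d(z_w-z_u)\wedge d\log(z_w-z_u)=0$.

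Let $\TT=C+i\h_\RR$, a convex open subset of $\hreg$. Let $\widetilde\h$ be the universal cover of $\hreg$, with a fixed lift of $\TT$, also called $\TT$. Put $X=\widetilde\h\times\widetilde\h$, and let $\cL$ be the space of solutions of \eqref{system} on $X$. It has dimension $|W|$. Multiplication by a scalar $t\ne0$ lifts to $\widetilde\h$ once $\arg t$ is chosen; we take $\arg(\pm i)=\pm\pi/2$. For $p=(x,y)\in X$ write $tp=(tx,y)$. If $g\in\cL$, then $g(tp)$ satisfies the ordinary differential equation of the introduction, and every solution of that equation arises from a unique $g$.

\begin{definition}
A point $p\in X$ is \emph{admissible} if no difference $z_u(p)-z_w(p)$ is a nonzero real number. The \emph{canonical solution} $Y_w(p)\in\cL$ at an admissible point is defined by
$$e^{tz_w(p)}\,Y_w(p)(tp)\longrightarrow w\qquad\text{as } t\to\infty,\ |\arg t|\le\pi/2 .$$
The \emph{Stokes matrix} $S(p)$ is defined by $Y_w(p)=\sum_u S_{uw}(p)\,Y_u(e^{-\pi i}p)$.
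\end{definition}

We allow some $z_w(p)$ to coincide. For every $p$, the point $e^{i\theta}p$ is admissible for all $\theta$ outside a discrete set, so the matrices $S(e^{i\theta}p)$ are the Stokes matrices of the equation for all choices of a half-plane. For constant $c$, the existence and uniqueness of $Y_w(p)$ will come out of our proof.

\subsection{The braid group and the Hecke algebra}\label{braid}

The braid group $\Br$ of $W$ is the deck group of $\widetilde\h\to\hreg/W$ \cite{De}. It commutes with scalars. The points of $\widetilde\h$ with regular real part form the disjoint union of the sets $a\TT$, $a\in\Br$. At a generic boundary point $x$ of $\TT$, exactly one simple root $\alpha$ has $\re\alpha(x)=0$. We normalize the generator $\bs$ above $s=s_\alpha$ as follows: on the other side of $x$ lies $\bs\TT$ if $\im\alpha(x)<0$, and $\bs^{-1}\TT$ if $\im\alpha(x)>0$.

Let $\bw_0$ be the positive lift of $w_0$. When a generic $x\in\TT$ is rotated clockwise through the angle $\pi$, each positive root crosses the negative imaginary axis once. Therefore
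\begin{equation}\label{half}
e^{-\pi i}x=\bw_0\cdot(-w_0x)\qquad\text{for } x\in\TT,
\end{equation}
where $-w_0x$ is taken in $\TT$. Write $a\mapsto a^*$ for the automorphism of $\Br$ which inverts each generator. When a braid multiplies an element of $\CC W$, it stands for its image in $W$.

The Hecke algebra $\cH$ over $\ZZ[v^{\pm1}]$ is the quotient of the group algebra of $\Br$ by the relations $(H_s-v^{-1})(H_s+v)=0$, where $H_a$ denotes the image of $a$. For a reduced expression $w=s_1\cdots s_k$, put $H_w=H_{s_1}\cdots H_{s_k}$ and $\overline H_w=H_{s_1}^{-1}\cdots H_{s_k}^{-1}$. The $R$-polynomials of \cite{KL} are defined by
\begin{equation}\label{Rpoly}
H_w=\sum_{u\le w}v^{\ell(w)-\ell(u)}R_{u,w}(v^{-2})\,\overline H_u .
\end{equation}
Let $\cH_c$ be the complex algebra defined in the same way, with $v$ replaced by $v_s=e^{-\pi i c(s)}$ in the relation for $H_s$. For constant $c$ it is a specialization of $\cH$.

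\subsection{Soergel bimodules}

Let $R=\RR[\h_\RR]$, with linear functions in degree $2$. Let $\cK$ be the bounded homotopy category of graded Soergel bimodules. We write its tensor product as juxtaposition, and $\Hom(M,N)=\bigoplus_{j,k}\mathrm{Hom}(M,N[j](k))$. Angle brackets denote the triangulated subcategory generated by some objects and all their grading shifts. We use the following facts.

\begin{itemize}
\item \cite{So} Up to shift, the indecomposable Soergel bimodules are the $B_w$, $w\in W$. For a reduced expression of $w$, the product $B_{s_1}\cdots B_{s_k}$ is the sum of $B_w$ and shifts of various $B_u$ with $u<w$. Products over proper subwords involve only such $B_u$. The spaces of morphisms are free $R$-modules of finite rank. The Grothendieck ring of $\cK$ is $\cH$, with $[R(1)]=v$ and $[B_s]=H_s+v$.
\item \cite{R} The complexes $F_s=(B_s\to R(1))$ and $F_s^{-1}=(R(-1)\to B_s)$, with $B_s$ in degree $0$, are mutually inverse, and the $F_s$ satisfy the braid relations. This defines invertible objects $F_a$, $a\in\Br$, with $[F_a]=H_a$.
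\item \cite[Theorem 1.1]{LW} For a reduced expression of $w$, put $\Delta_w=F_{s_1}\cdots F_{s_k}$ and $\nabla_w=F_{s_1}^{-1}\cdots F_{s_k}^{-1}$. Then
\begin{equation}\label{orth}
\Hom(\Delta_w,\nabla_w)\cong R,\qquad \Hom(\Delta_u,\nabla_w)=0\ \text{ for } u\ne w .
\end{equation}
\end{itemize}

The complex of morphisms from $M$ to $N$ is a bounded complex of graded free $R$-modules. Let $\chi(M,N)\in\ZZ[v^{\pm1}]$ be its Euler characteristic, where $R(k)$ counts as $v^k$. It depends linearly on $[N]\in\cH$. An object $E$ is \emph{exceptional} if $\Hom(E,E)=R$. A \emph{full exceptional collection} is an ordered set of exceptional objects which generate $\cK$, such that $\Hom$ between distinct members vanishes in one fixed direction.

\section{Main theorems}

\begin{theorem}\label{mainreal}
Let $W$ be a finite Coxeter group and $c$ any parameter. There is a linear isomorphism $\Psi:\cH_c\to\cL$ with the following properties.
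\begin{itemize}
\item For $x,y\in C$, the solutions $g_w^+=\Psi(H_w)$ and $g_w^-=\Psi(\overline H_w)$ are the only ones with
$$e^{t(wx,y)}g_w^\pm(tx,y)\longrightarrow w\qquad\text{as } t\to\pm i\infty .$$
\item In particular, for constant $c$ the Stokes matrix relating them is given by
$$g_w^+=\sum_{u\le w}e^{-\pi ic(\ell(w)-\ell(u))}\,R_{u,w}(e^{2\pi ic})\,g_u^- .$$
\end{itemize}
\end{theorem}

\begin{theorem}\label{main}
Let $W$ be a finite Coxeter group. To each admissible $p\in X$ one can attach objects $E_w(p)\in\cK$, $w\in W$, defined up to isomorphism and locally constant in $p$, such that the following hold.
\begin{itemize}
\item[(a)] They form a full exceptional collection, with
$$\Hom(E_u(p),E_w(p))=0\qquad\text{if } u\neq w \text{ and } J_u(p)\le J_w(p).$$
For $x,y\in C$ one has $E_w(ix,y)=\Delta_w$ and $E_w(-ix,y)=\nabla_w$.

\item[(b)] For every constant $c\in\CC$, with $v=e^{-\pi ic}$,
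$$Y_w(p)=\Psi\big([E_w(p)]\big),\qquad S_{uw}(p)=\chi\big(E_u(p),E_w(p)\big).$$
Each $S_{uw}(p)$ is a polynomial in $2i\sin\pi c$ with integer coefficients.

\item[(c)] For $a,b\in\Br$ one has $E_{bwa^{-1}}(ax,by)\cong F_{b^*}\,E_w(x,y)\,F_a^{-1}$.

\item[(d)] Suppose that $z_{w'}-z_w$ is a positive real number at $p_0\in X$, and that no third $z_u$ has the same imaginary part there. Let $p_1,p_2$ be admissible points sufficiently close to $p_0$, with $J_w<J_{w'}$ at $p_1$ and $J_w>J_{w'}$ at $p_2$. Then $E_{w'}(p_1)\cong E_{w'}(p_2)$, and $E_w(p_2)$ is the mutation of $E_w(p_1)$ through this object. That is, there is a distinguished triangle
$$M\to E_w(p_1)\to E_w(p_2)\to M[1],\qquad M\in\langle E_{w'}(p_2)\rangle .$$
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{mainreal} and \ref{main}]
Theorem \ref{mainreal} follows from Theorem \ref{hecke} and \eqref{Rpoly}. The objects $E_w(p)$ are constructed in Section \ref{cat}, where Theorem \ref{family} gives (a), (c) and (d). Part (b) is Theorem \ref{stokes}.
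\end{proof}

\section{Several techniques}

\subsection{A solution on a large domain}

\begin{lemma}\label{K}
Let $U$ be the set of $(x,y)\in\hreg\times\TT$ such that $\alpha(x)\notin(-\infty,0]$ for all $\alpha>0$. The system \eqref{system} has a solution $K$ on $U$ such that
$$e^{t(x,y)}K(tx,y)=1+O(1/t)\qquad\text{as } t\to+\infty,$$
uniformly on compact subsets of $U$.
\end{lemma}

\begin{proof}
Fix $\xi\in C$, and let $(x,y)$ range over a compact subset of $U$. All estimates below are uniform on this subset. For $t\ge1$ and $\sigma\ge0$ put $r=t+\sigma$. The ray $\sigma\mapsto(tx+\sigma\xi,y)$ stays in $U$, and $1/\alpha(tx+\sigma\xi)=O(1/r)$ for each root. On this ray, the equation for $h=e^{z_1}g$ is
\begin{equation}\label{ray}
\frac{dh}{d\sigma}=-(\Lambda+A)h,\qquad Ah=\sum_{\alpha>0}\frac{c_\alpha\,\alpha(\xi)}{\alpha(tx+\sigma\xi)}\,hs_\alpha .
\end{equation}
Here $\Lambda$ is diagonal with entries $\lambda_w=(w\xi-\xi,y)$. We have $\lambda_1=0$, and $\re\lambda_w<0$ for $w\ne1$ by \eqref{bruhat}. Write $h_1$ for the coefficient of the identity in $h$, and $h_\perp$ for the remaining part. Note that $A=O(1/r)$, and that $(Ah)_1$ depends only on $h_\perp$.

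We first show that a bounded solution of \eqref{ray} with $h_1\to0$ is zero. Let $m(\sigma)$ be the supremum of $|h|$ on $[\sigma,\infty)$. For $w\ne1$, boundedness gives
$$h_w(\sigma)=\int_\sigma^\infty e^{\lambda_w(\sigma'-\sigma)}(Ah)_w(\sigma')\,d\sigma'=O(m/r).$$
Then $dh_1/d\sigma=O(m/r^2)$, so $h_1=O(m/r)$ as well. Hence $m=O(m/r)$, which forces $h=0$.

Next we construct a solution. Since $\lambda_{s_\alpha}=-\alpha(\xi)\alpha(y)$, the function
$$h^0=1+\sum_{\alpha>0}\frac{c_\alpha\,s_\alpha}{\alpha(tx+\sigma\xi)\,\alpha(y)}$$
satisfies $\Lambda h^0=-A\cdot1$. So the error $\varepsilon=dh^0/d\sigma+(\Lambda+A)h^0$ is $O(r^{-2})$. The function $h=h^0+f$ solves \eqref{ray} if
$$f(\sigma)=\int_\sigma^\infty e^{\Lambda(\sigma'-\sigma)}(Af+\varepsilon)(\sigma')\,d\sigma' .$$
On the part of the ray where $r\ge r_0$, use the norm $\|f\|=\sup\,(r|f_1|+r^{3/2}|f_\perp|)$. The integral of the term $\varepsilon$ has bounded norm. We have $(Af)_1=O(r^{-5/2}\|f\|)$ and $(Af)_\perp=O(r^{-2}\|f\|)$, so the integral of the term $Af$ has norm $O(r_0^{-1/2}\|f\|)$. For large $r_0$, the contraction principle gives a solution $h=1+O(1/r)$, holomorphic in $(x,y)$. It extends to the whole ray.

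Take $t=1$ and put $K(x,y)=e^{-(x,y)}h(0)$. By the uniqueness proved above, $e^{z_1}K$ restricts to $h$ on each of our rays. So $K$ satisfies the equation in the direction $\xi$, and has the required asymptotics.

It remains to check the other equations. For a constant vector field $\zeta$ on $\h\times\h$, write the corresponding equation of \eqref{system} as
$$L_\zeta g=0,\qquad L_\zeta=\partial_\zeta+\mathrm{diag}(\partial_\zeta z_w)+N_\zeta .$$
The matrix $N_\zeta$ has zero diagonal and is bounded along each ray. By integrability, the function
$$e^{z_1}L_\zeta K=\partial_\zeta h+\mathrm{diag}\big(\partial_\zeta(z_w-z_1)\big)h+N_\zeta h,\qquad h=e^{z_1}K,$$
solves \eqref{ray}. As $\sigma\to\infty$, the first term tends to zero by Cauchy's estimates. The second is bounded, because $\partial_\zeta z_w=O(r)$ and $h_\perp=O(1/r)$, and its coefficient of the identity is zero. The third is bounded, and its coefficient of the identity tends to zero. By uniqueness, $L_\zeta K=0$.
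\end{proof}

\subsection{Mixing standard and costandard objects}

For $I\subseteq W$ put
$$\cD_I=\langle\Delta_u:u\in I\rangle,\qquad \cN_I=\langle\nabla_u:u\in I\rangle,$$
and let $[1,w)=\{u:u<w\}$. We use a standard fact \cite{Bo}. Suppose that $\Hom(\cD,\cN)=0$ for two triangulated subcategories. Then each object $M$ of the triangulated category which they generate lies in a functorial triangle $D\to M\to N$ with $D\in\cD$ and $N\in\cN$. Within this category, $\cN$ is the right orthogonal $\cD^\perp$. We call $N$ the projection of $M$ to $\cD^\perp$.

\begin{lemma}\label{mix}
For every $I\subseteq W$, the subcategories $\cD_I$ and $\cN_{W\setminus I}=\cD_I^\perp$ generate $\cK$. For $w\notin I$, let $E(w,I)$ be the projection of $\Delta_w$ to $\cD_I^\perp$. Then $E(w,I)$ is exceptional and depends only on $w$ and $I\cap[1,w)$. There are distinguished triangles
\begin{equation}\label{triangles}
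D\to\Delta_w\to E(w,I),\qquad N\to E(w,I)\to\nabla_w,
\end{equation}
with $D\in\cD_{I\cap[1,w)}$ and $N\in\cN_{[1,w)\setminus I}$.
\end{lemma}

\begin{proof}
There are evident maps $F_s\to B_s\to F_s^{-1}$. Multiplying them along a reduced expression gives maps $\Delta_w\to B_{s_1}\cdots B_{s_k}\to\nabla_w$, whose cones lie in $\langle B_u:u<w\rangle$. By induction on the Bruhat order, for any choice of $X_u\in\{\Delta_u,\nabla_u\}$, the $X_u$ and the $B_u$ generate the same subcategory when $u$ runs over a Bruhat ideal. Together with \eqref{orth}, this proves the first claim.

Complete the map $\Delta_w\to\nabla_w$ to a triangle $M\to\Delta_w\to\nabla_w$. Then $M\in\langle B_u:u<w\rangle$, so there is a triangle $D\to M\to N$ with $D\in\cD_{I\cap[1,w)}$ and $N\in\cN_{[1,w)\setminus I}$. Let $E$ be the cone of $D\to\Delta_w$. The octahedral axiom gives a triangle $N\to E\to\nabla_w$. Thus $E\in\cN_{W\setminus I}$, and so $E=E(w,I)$. This construction uses only $I\cap[1,w)$. Finally, by \eqref{orth},
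$$\Hom(E,E)=\Hom(\Delta_w,E)=\Hom(\Delta_w,\nabla_w)=R.\qedhere$$
\end{proof}

\section{Symmetries of the system}\label{sym}

Call the sets $a\TT\times b\TT\subset X$, for $a,b\in\Br$, the \emph{tubes}.

\subsection{WLOG $p$ lies in a tube}

Let $\rho_\theta(x,y)=(e^{i\theta}x,e^{-i\theta}y)$. This flow preserves every $z_w$. Along it, the derivative of a solution $g$ is $i(\Omega g-g\Omega)=0$. So every solution is invariant under $\rho_\theta$, and the canonical solutions at $p$ and $\rho_\theta p$ are defined by the same condition. For any $p$, the point $\rho_\theta p$ lies in a tube for all $\theta$ outside a discrete set.

\subsection{WLOG the tube is $\TT\times\TT$}

The system \eqref{system} is invariant under $W\times W$. So the formulas
$$(g\cdot a)(x,y)=g(ax,y)\,a,\qquad (b\cdot g)(x,y)=b\,g(x,b^{-1}y)$$
define commuting right and left actions of $\Br$ on $\cL$. Since $z_{bwa^{-1}}(ax,by)=z_w(x,y)$, the definition of canonical solutions gives
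\begin{equation}\label{Yequiv}
Y_{bwa^{-1}}(ax,by)=b\cdot Y_w(x,y)\cdot a^{-1}.
\end{equation}

\subsection{Exchanging $x$ and $y$}

The system is also invariant under the involution $g\mapsto g^\flat$, where $g^\flat_w(x,y)=g_{w^{-1}}(y,x)$. It relates the two actions by $\bs^{-1}\cdot g=(g^\flat\cdot\bs)^\flat$.

\section{Calculations in the Hecke algebra}

\begin{theorem}\label{hecke}
For any parameter $c$ there is a linear isomorphism $\Psi:\cH_c\to\cL$ with
\begin{equation}\label{bimod}
b\cdot\Psi(h)\cdot a=\Psi(H_{b^*}hH_a).
\end{equation}
Put $g_w^+=\Psi(H_w)$ and $g_w^-=\Psi(\overline H_w)$. For each $p\in\TT\times\TT$ there is $\epsilon>0$ such that
\begin{equation}\label{asym}
g_w^\pm(tp)=e^{-tz_w(p)}\big(w+O(1/t)\big)\qquad\text{as } t\to\infty,\ |\arg t\mp\pi/2|\le\epsilon .
\end{equation}
If $p\in C\times C$, then $g_w^\pm$ is the only solution with this leading term on the ray $\arg t=\pm\pi/2$.
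\end{theorem}

The proof takes up this section. The function $K^w(x,y)=K(wx,y)\,w$ solves \eqref{system} on
$$U_w=\{(x,y):\ y\in\TT,\ \gamma(x)\notin(-\infty,0]\text{ for all roots }\gamma\text{ with } w\gamma>0\}.$$
No root takes a real value on $\pm i\TT$, so $U_w$ contains both sets $(\pm i\TT)\times\TT$. Define $g_w^\pm\in\cL$ to be the solution which equals $K^w$ on the convex set $(\TT\cap\pm i\TT)\times\TT$. It then equals $K^w$ on the lift of $(\pm i\TT)\times\TT$ obtained by rotating $\TT$ through $\pm\pi/2$. So Lemma \ref{K} gives \eqref{asym}. Also $g_1^+=g_1^-$, since $U_1$ contains $\TT\times\TT$.

By \eqref{asym}, both families $g^\pm_w$ are bases of $\cL$. Moreover, for $g=\sum_u m_ug_u^\pm$ and $p\in\TT\times\TT$,
\begin{equation}\label{size}
|g(\pm i\sigma p)|\ \text{ is comparable to }\ \max_u|m_u|\,e^{\pm\sigma J_u(p)}\qquad\text{as }\sigma\to+\infty .
\end{equation}
For real $p$ all $J_u(p)$ vanish, and the last claim of the theorem follows.

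Let $s=s_\alpha$ be a simple reflection. We claim that
\begin{equation}\label{step}
g_w^+\cdot\bs=g_{ws}^+,\qquad g_w^-\cdot\bs^{-1}=g_{ws}^-\qquad\text{if } ws>w .
\end{equation}
Choose $x_0$ with $\alpha(x_0)=0$ at which all other positive roots have positive real and imaginary parts. Take $x\in\TT\cap i\TT$ close to $x_0$, and rotate its component along $\alpha$ clockwise through $\pi$. This path ends at $\bs x$. Along it, the roots other than $\pm\alpha$ are not real, while the argument of $\alpha$ stays in $(-\pi,\pi/2)$. Since $w\alpha>0$, the path stays in $U_w$. Hence
$$g_w^+(\bs x,y)\,s=K(wsx,y)\,ws=g_{ws}^+(x,y).$$
The complex conjugate path proves the second formula in \eqref{step}.

Next we show that the right action of $\bs$ on $\cL$ satisfies
\begin{equation}\label{quad}
(\bs-v_s^{-1})(\bs+v_s)=0 .
\end{equation}
The monodromy depends continuously on $c$, so we may assume $2c_\alpha\notin\ZZ$. Fix $y$ and a generic point $x_1$ of the wall $\alpha=0$ of $C$, and restrict the system to the line $x=x_1+r\alpha/2$. Let $\mu$ be right multiplication by $s$ on $\CC W$. The resulting equation has a simple pole at $r=0$ with residue $-c_\alpha\mu$. It therefore has a unique fundamental solution $P(r)r^{-c_\alpha\mu}$ with $P$ holomorphic and $P(0)=1$. The symmetry $g(r)\mapsto\mu g(-r)$ gives $\mu P(-r)\mu=P(r)$. In this basis, the operator $g(r)\mapsto\mu g(e^{-\pi i}r)$ has the matrix $\mu e^{\pi ic_\alpha\mu}$. This matrix is diagonalizable with eigenvalues $v_s^{-1}$ and $-v_s$, which proves \eqref{quad}.

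Define $\Psi(H_w)=g_w^+$. By \eqref{step} and \eqref{quad}, $\Psi(hH_s)=\Psi(h)\cdot\bs$ for all $h$. Since $g_1^-=g_1^+$, the second formula in \eqref{step} gives $\Psi(\overline H_w)=g_w^-$.

It remains to identify the left action. For $x,y\in C$, invariance under $\rho_\theta$ and its holomorphic extension gives $g^+_w(y,tx)=g^+_w(ty,x)$. So $(g_w^+)^\flat$ has the same leading term as $g_{w^{-1}}^+$ on the ray $\arg t=\pi/2$, and the two are equal. Thus $\flat$ corresponds to the antiautomorphism $H_w\mapsto H_{w^{-1}}$. It follows that $\bs^{-1}\cdot\Psi(h)=\Psi(H_sh)$, which proves \eqref{bimod}.

\begin{remark}
For $W=\{1,s\}$ and $(x,y)=1$, the sum of the two coefficients of $K(tx,y)$ is $\sqrt{2t/\pi}\,K_{c+1/2}(t)$, where $K_\nu$ is the modified Bessel function. The identity $g_s^+-g_s^-=2i\sin(\pi c)\,g_1^+$ then reduces to the classical formula $K_\nu(e^{\pi i}t)+K_\nu(e^{-\pi i}t)=2\cos(\pi\nu)K_\nu(t)$.
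\end{remark}

\section{Calculations with Soergel bimodules}\label{cat}

\begin{theorem}\label{family}
There are objects $E_w(p)$, locally constant on the admissible points, which satisfy parts (a), (c) and (d) of Theorem \ref{main}. They also satisfy $E_w(\rho_\theta p)\cong E_w(p)$ and
\begin{equation}\label{dual}
\Hom\big(E_u(p),E_w(e^{-\pi i}p)\big)=\begin{cases}R&\text{if } u=w,\\ 0&\text{if } u\ne w.\end{cases}
\end{equation}
\end{theorem}

Call $p$ \emph{$w$-generic} if $J_u(p)\ne J_w(p)$ for all $u\ne w$. For such $p$ put
$$I_w(p)=\{u:J_u(p)<J_w(p)\}.$$
If $p\in\TT\times\TT$ is $w$-generic, define
$$E_w(p)=E\big(w,I_w(p)\big).$$
Define $E_w(p)$ at the $w$-generic points of all other tubes by the formula in Theorem \ref{main}(c). We extend the definition in two steps.

\subsection{Passing from one tube to another}

\begin{lemma}\label{facet}
The function $E_w$ extends to a locally constant function on the set of all $w$-generic points. In particular, $E_w(\rho_\theta p)\cong E_w(p)$ for such points.
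\end{lemma}

\begin{proof}
Take a small ball of $w$-generic points. Two of its points which lie in tubes can be joined, inside the ball, by a path which crosses the walls $\re\alpha(x)=0$ and $\re\alpha(y)=0$ one at a time. So it is enough to consider one crossing. After applying $\Br\times\Br$, it separates $\TT\times\TT$ from $\bs\TT\times\TT$ or from $\TT\times\bs\TT$. We treat the first case; the second is obtained by exchanging left and right.

Let $(x,y)$ be the crossing point and $s=s_\alpha$. Then $y\in\TT$, $\re\alpha(x)=0$ and $\im\alpha(x)<0$. If $u<us$, then \eqref{edge} gives
\begin{equation}\label{sign}
J_u-J_{us}=\im\alpha(x)\cdot\re\,(u\alpha)(y)<0 .
\end{equation}
Put $I=I_w(x,y)$. On the first side, $E_w$ is the projection of $\Delta_w$ to $\cD_I^\perp$. On the second side it is $E(ws,Is)F_s^{-1}$. This is the projection of $\Delta'_w$ to the right orthogonal of $\langle\Delta'_u:u\in I\rangle$, where $\Delta_u'=\Delta_{us}F_s^{-1}$.

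If $u<us$, then $\Delta'_u=\Delta_u$. If $us<u$, then the map $F_s\to F_s^{-1}$ gives a map $\Delta_u=\Delta_{us}F_s\to\Delta'_u$, whose cone lies in $\langle\Delta_{us}\rangle=\langle\Delta'_{us}\rangle$. In this case, \eqref{sign} shows that $us\in I$ whenever $u\in I\cup\{w\}$. Hence $\langle\Delta'_u:u\in I\rangle=\cD_I$, and $\Delta_w$ and $\Delta'_w$ have the same projection.

The last claim holds because the path $\rho_\theta p$ consists of $w$-generic points.
\end{proof}

\subsection{Points where imaginary parts coincide}

\begin{lemma}\label{wall}
Let $p\in X$ and $w\in W$. Suppose that no $z_u(p)-z_w(p)$ is a positive real number. Then $E_w$ is constant on the $w$-generic points of a neighbourhood of $p$.
\end{lemma}

\begin{proof}
Choose $\theta_1$ and $\theta_2=\theta_1+\pi/2$ so that both points $(x_j,y_j)=\rho_{\theta_j}p$ lie in tubes, say $a_j\TT\times b_j\TT$. Let
$$A_j=\{u:\ b_j^{-1}ua_j<b_j^{-1}wa_j\}.$$
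By Lemmas \ref{mix} and \ref{facet}, for $w$-generic $p'$ near $p$, the object $E_w(p')$ depends only on $I_w(p')\cap A_1$. It also depends only on $I_w(p')\cap A_2$.

If $u\in A_j$, then \eqref{bruhat} gives $(u\re x_j,\re y_j)>(w\re x_j,\re y_j)$. Since $\re x_2=-\im x_1$ and $\re y_2=\im y_1$, we have
$$(u\re x_1,\re y_1)+(u\re x_2,\re y_2)=\re z_u(p)\qquad\text{for every } u.$$
So $u\in A_1\cap A_2$ implies $\re z_u(p)>\re z_w(p)$. By our assumption, it then implies $J_u(p)\ne J_w(p)$.

Take a small ball around $p$ which meets the hypersurface $J_u=J_w$ only if $p$ lies on it. Each such $u$ is missing from $A_1$ or from $A_2$. Therefore $E_w$ does not change when we cross just one of these hypersurfaces.

It remains to see that two of them meet in codimension at least $2$, so that their intersections can be avoided. The function $J_u-J_w=\im((u-w)x,y)$ is a real quadratic form of rank at least $4$, and so is irreducible. The forms for two different $u$ are not proportional, because the elements of $W$ lie on a sphere in $\mathrm{End}(\h_\RR)$, and no three of them are collinear.
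\end{proof}

For admissible $p$, define $E_w(p)$ to be the value given by Lemma \ref{wall}. It is locally constant in $p$. The formula in (c), and invariance under $\rho_\theta$, follow from the corresponding statements at nearby generic points.

\subsection{Proof of Theorem \ref{family}}

To prove \eqref{dual} and the first claim of (a), we may move $p$ slightly and then apply (c). So assume that $p=(x,y)\in\TT\times\TT$ and that all $J_u(p)$ are distinct. If a given pair had $J_u=J_w$, we can arrange that $J_u<J_w$ afterwards, because $z_u-z_w$ is an open map. Write $E_w=E_w(p)$ and $I_w=I_w(p)$, and let $I^w=\{u:J_u>J_w\}$.

By Lemma \ref{mix}, $E_w$ is exceptional, and
\begin{equation}\label{both}
E_w\in\cD_{I_w\cup\{w\}}\cap\cN_{I^w\cup\{w\}} .
\end{equation}
By \eqref{orth}, $\Hom(E_u,E_w)=0$ when $J_u<J_w$. The first triangle in \eqref{triangles} shows, by induction, that the $E_w$ generate $\cK$.

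Now let $E_w^\vee=E_w(e^{-\pi i}p)$. By \eqref{half} and (c),
$$E^\vee_w=E_{ww_0}(-w_0x,y)\,F_{\bw_0}^{-1}.$$
We have $J_{uw_0}(-w_0x,y)=-J_u(p)$. We also have $\Delta_{uw_0}F_{\bw_0}^{-1}=\nabla_u$, since $F_{\bw_0}=\Delta_{u^{-1}}\Delta_{uw_0}$. So there is a triangle
$$N\to\nabla_w\to E_w^\vee,\qquad N\in\cN_{I^w},\quad E^\vee_w\in\cN_{I^w}^\perp .$$
If $J_u>J_w$, then $E_u\in\cN_{I^w}$, so $\Hom(E_u,E^\vee_w)=0$. If $J_u\le J_w$, then $\Hom(E_u,N)=0$ by \eqref{both}, and so
$$\Hom(E_u,E^\vee_w)=\Hom(E_u,\nabla_w)=\Hom(\Delta_u,\nabla_w).$$
This proves \eqref{dual}.

For $x,y\in C$, the points $(e^{i\theta}x,y)$ with $0<|\theta|<\pi$ are admissible. By \eqref{bruhat}, the set $I_w\cap[1,w)$ is empty near $\theta=\pi/4$ and equals $[1,w)$ near $\theta=-\pi/4$. So \eqref{triangles} gives $E_w(ix,y)=\Delta_w$ and $E_w(-ix,y)=\nabla_w$. This completes (a).

In (d), the first claim is Lemma \ref{wall} applied to $w'$. For the second, use $\rho_\theta$ and (c) to assume $p_0\in\TT\times\TT$, and let $I=\{u:J_u(p_0)<J_w(p_0)\}$. Then
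$$E_w(p_1)=E(w,I),\qquad E_w(p_2)=E(w,I\cup\{w'\}),\qquad E_{w'}(p_2)=E(w',I).$$
Take the triangle $D\to\Delta_w\to E_w(p_2)$ with $D\in\cD_{I\cup\{w'\}}$, and project it to $\cD_I^\perp$. The projection kills $\cD_I$, sends $\Delta_{w'}$ to $E(w',I)$, and fixes $E_w(p_2)$. This gives the required triangle.

\section{Calculation of the Stokes matrices}

\begin{theorem}\label{stokes}
Let $c$ be constant, $v=e^{-\pi ic}$, and $p$ admissible. The canonical solution $Y_w(p)$ exists, is unique, and equals $\Psi([E_w(p)])$. Moreover,
$$S_{uw}(p)=\chi\big(E_u(p),E_w(p)\big),$$
and the right hand side lies in $\ZZ[v^{-1}-v]$.
\end{theorem}

By \eqref{Yequiv} and \eqref{bimod}, canonical solutions transform under $\Br\times\Br$ exactly as the classes $[E_w(p)]$ do in Theorem \ref{main}(c). Both are invariant under $\rho_\theta$. So for the first claim we may assume that $p\in\TT\times\TT$.

Let $Y=\Psi([E_w(p)])$. Fix $u\ne w$. If $J_u(p)\ge J_w(p)$, there are $w$-generic points arbitrarily close to $p$ where $J_u>J_w$. The first triangle in \eqref{triangles}, taken at such a point, shows that $H_u$ does not occur in $[E_w(p)]$. The second triangle can be used in the same way. Hence
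\begin{equation}\label{tri}
Y\in g_w^++\sum_{J_u(p)<J_w(p)}\CC g_u^+,\qquad\qquad Y\in g_w^-+\sum_{J_u(p)>J_w(p)}\CC g_u^- .
\end{equation}

Consider the function
$$f(t)=t\big(e^{tz_w(p)}Y(tp)-w\big),\qquad |t|\ge1 .$$
By \eqref{asym} and \eqref{tri}, it is bounded on the two sectors $|\arg t\mp\pi/2|\le\epsilon$, for small $\epsilon>0$. It grows at most exponentially, because $Y(tp)$ satisfies a linear equation with bounded coefficients. The remaining sector $|\arg t|\le\pi/2-\epsilon$ has opening less than $\pi$, so $f$ is bounded there too, by the Phragm\'en--Lindel\"of principle. Thus $Y$ is a canonical solution.

By \eqref{size}, the difference of two canonical solutions lies in both of the sums in \eqref{tri}. By \eqref{Rpoly}, for every $I\subseteq W$ the family
\begin{equation}\label{mixed}
\{H_u:u\in I\}\cup\{\overline H_u:u\notin I\}
\end{equation}
is unitriangular with respect to the standard basis. So the two sums intersect in zero, and the canonical solution is unique.

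For any admissible $p$, the classes $[E_u(e^{-\pi i}p)]$ form a basis of $\cH$, and \eqref{dual} gives
$$[E_w(p)]=\sum_u\chi\big(E_u(p),E_w(p)\big)\,[E_u(e^{-\pi i}p)] .$$
Applying $\Psi$ proves the formula for $S(p)$.

Finally, the span of the $H_u$ over $\ZZ[v^{-1}-v]$ is a subring $\cH'$ of $\cH$ containing all $H_a$, $a\in\Br$. Each family \eqref{mixed} is a basis of $\cH'$. The class $[E(w,I)]$ is the component of $H_w$ in the span of the second part of that basis, so it lies in $\cH'$. By triangularity and (c), the classes $[E_w(p)]$ form a basis of $\cH'$ for every admissible $p$. The transition matrix between two such bases has entries in $\ZZ[v^{-1}-v]$. Since $v^{-1}-v=2i\sin\pi c$, this completes the proofs of Theorems \ref{stokes} and \ref{main}.

\section{Consequences}

In this section $c$ is a constant and $v=e^{-\pi ic}$. Let
$$b_w\in H_w+\sum_{u<w}v\ZZ[v]H_u$$
be the Kazhdan--Lusztig basis. By \cite{KL}, $b_w$ is the only element of this form fixed by the involution $v\mapsto v^{-1}$, $H_u\mapsto\overline H_u$. By \cite{EW}, $b_w=[B_w]$.

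\subsection{The Kazhdan--Lusztig basis and lowest weights}

Let $\mathbf a$ be Lusztig's function, and put $n(w)=\mathbf a(w)-\mathbf a(w_0w)$.

\begin{corollary}\label{KLcor}
\leavevmode
\begin{itemize}
\item[(a)] The element $b_w$ is the only $h\in H_w+\sum_{u<w}v\ZZ[v]H_u$ such that the solution $\Psi(h)$ is real on $C\times C$ for all real $c$.
\item[(b)] Let $c$ be negative and irrational, and $p\in X$. As $t\to0^+$, the function $t^{c\,n(w)}\Psi(b_w)(tp)$ has a nonzero limit. This limit lies in the sum of the isotypic components of $\CC W$ of those $\tau$ for which $h_c(\tau)=\frac12\dim\h-c\,n(w)$.
\end{itemize}
\end{corollary}

\begin{proof}
For real $c$, the map $g\mapsto\overline{g(\bar x,\bar y)}$ is an antilinear involution of $\cL$. It exchanges $g_u^+$ and $g_u^-$, by Theorem \ref{mainreal}. Since $\bar v=v^{-1}$, this proves (a).

In (b), the eigenvalues of $\Omega$ have the form $cn$ with $n\in\ZZ$, so no two of them differ by a nonzero integer. Every solution therefore has the form $g(tp)=P(t)t^{-\Omega}g_0$, with $P$ holomorphic and $P(0)=1$. By \eqref{half} and \eqref{bimod}, clockwise monodromy around $t=0$ is multiplication by $H_{w_0}^2$. On the solutions with $\Omega g_0=cng_0$ it acts by $v^{-2n}$, and these scalars are distinct.

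By the theorem of Mathas and Lusztig \cite[Theorem 2.3]{L2}, we have
$$b_wH_{w_0}^2\equiv v^{-2n(w)}b_w$$
modulo the span of the $b_u$ in strictly lower two-sided cells. For such $u$ one has $\mathbf a(u)>\mathbf a(w)$ and $\mathbf a(w_0u)<\mathbf a(w_0w)$, by \cite[11.7, 14.2]{L1} and \cite{EW}. So $\Psi(b_w)$ has a nonzero component with $n=n(w)$, and all its other components have $n>n(w)$. Since $c<0$, the first component dominates as $t\to0^+$.
\end{proof}

\subsection{Asymptotics of the Dunkl kernel}

Let $k=-c\ge0$ and $\delta=\prod_{\alpha>0}\alpha$. The Dunkl kernel $\mathcal E(x,y)$ is the entire eigenfunction of the Dunkl operators with eigenvalue $y$ and value $1$ at $x=0$. It satisfies $\mathcal E(x,y)=\mathcal E(y,x)=\mathcal E(wx,wy)$ and $\mathcal E(tx,y)=\mathcal E(x,ty)$; see \cite{O}, \cite{RJ}. Its average over $W$ is the generalized Bessel function.

\begin{corollary}
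There is a constant $\gamma\ne0$, depending only on $W$ and $k$, with the following properties.
\begin{itemize}
\item[(a)] For $x,y\in C$ and $w\in W$,
$$\lim_{t\to+\infty}\delta(tx)^k\delta(y)^k\,e^{-it(wx,y)}\,\mathcal E(itwx,y)=\gamma\,e^{\pi ik(\ell(w)-\ell(w_0)/2)} .$$
\item[(b)] For admissible $p=(x,y)$, as $t\to\infty$ with $|\arg t|\le\pi/2$,
$$\delta(tx)^k\delta(y)^k\sum_{w}\mathcal E(twx,-y)=\gamma\sum_w\chi\big(E_w(e^{\pi i}p),B_{w_0}\big)\,e^{-t(wx,y)}\big(1+O(1/t)\big).$$
\end{itemize}
\end{corollary}

The existence of the limits in (a), and the value of the limit for $w=1$, which determines $\gamma$, are due to R\"osler and de Jeu \cite{RJ}.

\begin{proof}
By the symmetry of $\mathcal E$, the function
$$G=\delta(x)^k\delta(y)^k\sum_w\mathcal E(wx,-y)\,w$$
solves \eqref{system} in both variables. Since $\mathcal E$ is single valued, $G\cdot\bs=e^{-\pi ik}G=v^{-1}G$ for every simple reflection $s$. The elements $h\in\cH_c$ with $hH_s=v^{-1}h$ for all $s$ are the multiples of
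$$[B_{w_0}]=\sum_wv^{\ell(w_0)-\ell(w)}H_w=\sum_wv^{\ell(w)-\ell(w_0)}\overline H_w .$$
So $G=\gamma\Psi([B_{w_0}])$ with $\gamma\ne0$.

For (a), evaluate $G$ at $(-itx,y)$ and use \eqref{asym}, noting that $\delta(-itx)^k=e^{-\pi ik\ell(w_0)/2}\delta(tx)^k$. For (b), formula \eqref{dual} at the point $e^{\pi i}p$ gives
$$[B_{w_0}]=\sum_w\chi\big(E_w(e^{\pi i}p),B_{w_0}\big)[E_w(p)].$$
Apply $\Psi$, use the estimate in the proof of Theorem \ref{stokes}, and add up the coefficients in $\CC W$.
\end{proof}

\subsection{Regular elements}

Let $w\in W$ have an eigenvector $x\in\hreg$ with eigenvalue $e^{-2\pi i/d}$, so that $w$ is a regular element in the sense of \cite{Sp}. Lift $x$ to $\widetilde\h$, and define $\bw\in\Br$ by $\bw x=e^{-2\pi i/d}x$. Then $\bw$ lies over $w$, and $\bw^d=\bw_0^2$ is the full twist.

\begin{corollary}\label{regular}
The category $\cK$ has a full exceptional collection $(E_u)_{u\in W}$ such that
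$$F_\bw E_uF_\bw^{-1}\cong E_{wuw^{-1}}.$$
In particular, $\cH$ has a basis over $\ZZ[v^{\pm1}]$ which is permuted by conjugation by $H_\bw$.
\end{corollary}

\begin{proof}
Complex conjugation lifts to an involution of $\widetilde\h$ preserving $\TT$. By Section \ref{braid}, it satisfies $\overline{ax}=a^*\bar x$. So $\bw^*\bar x=e^{2\pi i/d}\bar x$. Choose $\theta$ so that $p=(e^{i\theta}x,\bar x)$ is admissible. The element $(\bw,\bw^*)$ sends $p$ to $\rho_{-2\pi/d}\,p$. By Theorem \ref{family}, the objects $E_u(p)$ have the required property.
\end{proof}

\subsection{The group $H_3$}

For $W=H_3$ the system has rank $120$. As recorded in \cite{BP}, the sum of the reflections acts on the irreducible representations by the scalars $0,\pm3,\pm5,\pm15$. These are the values of $n(w)$ on the seven two-sided cells; see Table \ref{H3}, where the representations are named as in \cite{BP}.

\begin{table}[h]
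\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|c|}\hline
$\mathbf a(w)$ & 0 & 1 & 2 & 3 & 5 & 6 & 15\\ \hline
size of the cell & 1 & 18 & 25 & 32 & 25 & 18 & 1\\ \hline
$n(w)$ & $-15$ & $-5$ & $-3$ & 0 & 3 & 5 & 15\\ \hline
$\tau$ & $\mathbf 1_-$ & $\mathbf 3_+,\widetilde{\mathbf 3}_+$ & $\mathbf 5_-$ & $\mathbf 4_+,\mathbf 4_-$ & $\mathbf 5_+$ & $\mathbf 3_-,\widetilde{\mathbf 3}_-$ & $\mathbf 1_+$\\ \hline
\end{tabular}
\end{center}
\caption{Two-sided cells of $H_3$, and the $\tau$ with $h_c(\tau)=\frac32-c\,n(w)$}
\label{H3}
\end{table}

For negative irrational $c$, the solution $\Psi(b_w)$ therefore has order $h_c(\tau)-\frac32$ at $t=0$, where $\tau$ lies in the column of $w$. Its coefficients at $t=i\infty$ are the Kazhdan--Lusztig polynomials of $H_3$.

For $d=10$, the element $w$ of Corollary \ref{regular} has a centralizer of order $10$, and $w^5$ is central. So the exceptional collection consists of $10$ fixed objects and $22$ orbits of length $5$. For $d=6$ it consists of $6$ fixed objects and $38$ orbits of length $3$.

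\end{document}
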